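# The Second-Order Error in Planar Random Matching for Every Power Cost $p>1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal cost of matching two uniform samples of size $n$ on the two-dimensional torus, with cost equal to the $p$-th power of the distance, has mean of order $(\log n/n)^{p/2}$. The leading constant was recently identified for every $p$, but without a rate of convergence when $p\neq2$. For $p=2$, the best known error exceeds the predicted one by a factor $\log\log n$. We prove that the relative error is $O(1/\log n)$ for every $1<p<\infty$. The bound holds uniformly over unequal sample sizes, including the transport of one sample to Lebesgue measure. The proof builds a Kantorovich potential one frequency band at a time, down to a constant multiple of the distance between neighboring points.

**Keywords:** random matching, Wasserstein distance, finite-size correction, parabolic Monge–Ampère equation, strong approximation.

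## 1 Introduction

The Wasserstein distance between two samples from the same distribution is a basic quantity in geometric probability and in two-sample inference. Dimension two is critical for it: every scale between the spacing of the points and the size of the domain contributes comparably to the cost. The leading term is therefore logarithmic, and it is approached very slowly. In this paper we bound the error of that approximation.

### 1.1 Random Matching on the Flat Torus

Let $\mathbb T=\mathbb R^2/\mathbb Z^2$, $1<p<\infty$ and $2\le n\le m\le\infty$. Let $\mu_n$ and $\nu_m$ be the empirical measures of independent uniform samples of sizes $n$ and $m$, with $\nu_\infty$ equal to Lebesgue measure. Put
$$\varepsilon=(1/n+1/m)^{1/2}.$$
A *plan* is a probability measure $\pi$ on pairs $(x,D)\in\mathbb T\times\mathbb R^2$ under which $x$ has law $\mu_n$ and $x+\varepsilon D$ has law $\nu_m$. Thus
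$$\varepsilon^{-p}W_p^p(\mu_n,\nu_m)=\min_\pi\int|D|^p\,d\pi .$$

### 1.2 Results in the Existing Literature and Remaining Challenges

The order of the cost goes back to Ajtai, Komlós and Tusnády (1984). For $p=2$, Caracciolo et al. (2014) predicted that $\varepsilon^{-2}\mathbb EW_2^2$ equals $\log n/(4\pi)$ plus a term of constant order. Ambrosio, Stra and Trevisan (2019) proved the leading term. Ambrosio and Glaudo (2019) bounded the remainder by $O(\sqrt{\log n\log\log n})$. Goldman, Huesmann and Otto (2025) improved this to $O(\log\log n)$ for $m=\infty$. These are the best bounds we know of. Fluctuations around the mean were obtained by Feng and Mordant (2026).

For general $p$, the closest work is that of Armegioiu, Goldman, Grotto and Trevisan (2026). For $m=n$ they proved
$$\varepsilon^{-p}\,\mathbb EW_p^p\sim\kappa_p\Big(\frac{\log n}{4\pi}\Big)^{p/2},$$
and identified $\kappa_p$ through a parabolic Monge–Ampère flow. Huang et al. (2026) treated $p=1$ on the square. Neither limit theorem is stated with a rate.

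Two difficulties stand in the way of a sharp rate. First, for $p\ne2$ the linearized transport problem is itself nonlinear, and errors made on $\log n$ scales must add up to the contribution of a single scale. Second, matched points lie about $\sqrt{\log n}$ spacings apart, so linearization fails below that distance. Smoothing the samples avoids this failure but discards about $\log\log n$ scales.

### 1.3 Our Contributions

- We prove that the remainder is $O((\log n)^{p/2-1})$ for all $1<p<\infty$ and all $m\ge n$ (Theorem 1). For $p=2$ this is the predicted bounded remainder.
- We show that optimal plans stay close, at the scale of the spacing, to the graph of a bi-Lipschitz map (Corollary 1).
- We index each matched pair by its midpoint and read each sample's noise at the corresponding endpoint. Several nonlinear terms then cancel exactly, and no scale has to be discarded.

The flow and the optimal response to one frequency band are taken from Armegioiu et al. (2026). Building a corrector as a martingale in the scale is an idea of Chatzigeorgiou, Morfe, Otto and Wang (2025), for a linear equation. The use of Hopf–Lax transforms as dual potentials follows Ambrosio, Stra and Trevisan (2019).

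Section 2 describes the construction, Section 3 states the main results, and Section 4 discusses their limits. All proofs are in the appendices.

## 2 Framework and the Proposed Potential

Constants in $\lesssim$, $\asymp$ and $O(\cdot)$, and the letters $c,C$, depend only on $p$ and on the orders of the moments and derivatives involved. We write $\|\cdot\|_r$ for the norm of $L^r(\Omega\times\mathbb T)$. Frequencies $\omega$ range over $2\pi\mathbb Z^2$, and $\Pi_\Lambda$ is the projection onto $|\omega|\le\Lambda$.

### 2.1 The Monge–Ampère Profile

Armegioiu et al. (2026, Section 2.2) show that there is a unique strictly convex $C^2$ function $\phi$ on $[0,\infty)$ with
$$p\phi-y\phi'=\sqrt{\phi''\phi'/y},\qquad \phi'(0)=0,\qquad \phi''(0)=p\phi(0)>0,\qquad y^{-p}\phi(y)\to1. \tag{1}$$
Their constant is $\kappa_p=\phi(0)$. The function $u(t,q)=t^{p/2}\phi(|q|/\sqrt t)$, $q\in\mathbb R^2$, solves
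$$\partial_tu=\tfrac12\sqrt{\det H},\qquad H:=D_q^2u,\qquad u(0+,q)=|q|^p. \tag{2}$$
Put $S=S(t,q)=(t+|q|^2)^{1/2}$.

**Lemma 1.** *The function $u$ is smooth for $t>0$, and*
$$H\asymp S^{p-2}I,\qquad |\partial_t^iD_q^ju|\lesssim S^{p-2i-j},\qquad 0\le u-|q|^p\lesssim tS^{p-2}.$$

We can therefore use $\sigma=\nabla u(t,q)$ as a coordinate in place of $q$, and
$$S^{p-1}\asymp t^{(p-1)/2}+|\sigma|. \tag{3}$$
Call $G(t,\sigma)$ a *symbol of order $b$* if $|\partial_t^iD_\sigma^jG|\lesssim S^{b-2i-j(p-1)}$ for all $i,j$. By implicit differentiation, $q$ is a symbol of order $1$ and $v=u-\sigma\cdot q$ is a symbol of order $p$. Moreover, $\partial_tv=\partial_tu$ and $D_\sigma^2v=-H^{-1}$.

The linearization of (2) is
$$\mathcal A=\partial_t-\tfrac14\sqrt{\det H}\,H^{-1}\!:\!D_q^2 .$$
It annihilates $q$, $\nabla u$ and $\partial_tu$. Since $\mathcal A\nabla u=0$, in the coordinates $(t,\sigma)$ it reads
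$$\mathcal A=\partial_t-\tfrac14\sqrt{\det H}\,H\!:\!D_\sigma^2 .$$

**Lemma 2.** *There are $\beta>\max(2-p,0)$ and a symbol $M$ of order $-\beta$ such that $M\asymp S^{-\beta}$ and $\mathcal AM\gtrsim S^{-\beta-2}$.*

### 2.2 Coupling the Samples with White Noise

Bisect the unit square repeatedly, in alternating directions, until the rectangles have area in $[1/n,2/n)$. Write the histogram densities of the two samples on these rectangles as
$$\bar\mu=1+\varepsilon\alpha\zeta^X,\qquad \bar\nu=1+\varepsilon\alpha'\zeta^Y,\qquad \alpha=\frac1{\varepsilon\sqrt n},\qquad\alpha'=\frac1{\varepsilon\sqrt m}.$$
Then $\alpha^2+\alpha'^2=1$. If $m=\infty$, all terms containing $\alpha'$ are dropped.

**Lemma 3.** *The samples can be coupled with independent white noises $\xi^X,\xi^Y$, with zero modes removed, so that the following hold for every $r\ge2$ and for either pair $(\zeta,\xi)$.*

1. *The noises determine the histograms. Given the noises, $\mu_n$ and $\nu_m$ have means $\bar\mu$ and $\bar\nu$.*
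2. *For deterministic $\varphi$, $(\mathbb E|\langle\varphi,\zeta-\xi\rangle|^r)^{2/r}\lesssim\varepsilon\sum_\omega|\omega||\hat\varphi(\omega)|^2$.*
3. *If $\Lambda=\delta/\varepsilon$ with $0<\delta\le1$, then $\zeta-\Pi_\Lambda\xi=\operatorname{div}V$ with $\|V\|_r\le C_{r,\delta}$.*
4. *There is a probability density $\mu^\circ\ge1/2$ such that $\bar\mu-\mu^\circ=\varepsilon\operatorname{div}V'$ with $\|V'\|_r\lesssim1$.*

### 2.3 Construction of the Potential

The construction uses constants $R\ge1$, $\delta\le1$ and $\gamma>0$, chosen below. We assume that $n$ is large.

**Frequency bands.** Let $\Lambda=\delta/\varepsilon$ and $\Lambda_k=2^{k-K}\Lambda$, with $K$ chosen so that $\pi\le\Lambda_0<2\pi$. For $1\le k\le K$, let $A_k=\{\Lambda_{k-1}<|\omega|\le\Lambda_k\}$. Put
$$s_k=\sum_{\omega\in A_k}|\omega|^{-2}\asymp1,\qquad t_k=R+\sum_{l>k}s_l,\qquad \delta_k=\varepsilon\Lambda_k=2^{k-K}\delta .$$
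For fixed $R$ and $\delta$,
$$T:=t_0=\frac{\log n}{4\pi}+O(1).$$
Let $\xi_k^X,\xi_k^Y$ be the parts of the noises in $A_k$, and let $\mathcal F_k$ be generated by the first $k$ bands. For each fixed $q\in\mathbb R^2$, the field
$$\eta_k^q(z)=\alpha\,\xi_k^X(z-\varepsilon q/2)-\alpha'\xi_k^Y(z+\varepsilon q/2)$$
has the law of $\xi_k^X$.

For $\eta$ with spectrum in $A_k$ and a positive definite matrix $H$, define $\Phi[\eta,H]$ and $\Psi[\eta,H]$ by
$$\hat\Phi=-\frac{\hat\eta}{\omega\cdot H^{-1}\omega},\qquad \hat\Psi=-\frac{\omega^\perp\cdot H^{-1}\omega}{\omega\cdot H^{-1}\omega}\,\frac{\hat\eta}{|\omega|^2}. \tag{4}$$
Then $H^{-1}\nabla\Phi=\nabla\Delta^{-1}\eta+\nabla^\perp\Psi$.

**The recursion.** We construct smooth functions $F_k$, starting from $F_0=0$. Write
$$\sigma_k=\nabla F_k,\qquad q_k=q(t_k,\sigma_k),\qquad S_k=S(t_k,q_k).$$
At step $k$, take a smooth partition of unity $(\chi_i)$ on $\mathbb T$ with bounded overlap, supports of diameter $O(1/\Lambda_k)$, and $|\nabla^j\chi_i|\lesssim\Lambda_k^j$. Fix $z_i\in\operatorname{supp}\chi_i$, and set
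$$q^i=q_{k-1}(z_i),\qquad H_i=H(t_{k-1},q^i),\qquad \Phi_i=\Phi[\eta_k^{q^i},H_i],$$
$$N_{k,i}=1+|H_i|^{-1}\sum_{j=0}^2\Lambda_k^{1-j}\sup_{\operatorname{supp}\chi_i}|\nabla^j\Phi_i|.$$
Call $i$ *regular* if $S_{k-1}$ varies by at most a factor $2$ on $\operatorname{supp}\chi_i$. Call $i$ *active* if it is regular and $N_{k,i}\le\delta_k^{-\gamma}$. Define
$$f_k=\sum_{i\text{ active}}\chi_i\Phi_i,\qquad F_k=F_{k-1}+f_k .$$
Changing the sign of the $k$-th bands changes the sign of $f_k$. Hence $f_k$ is symmetric given $\mathcal F_{k-1}$.

**Endpoints and fluxes.** The endpoints attached to a midpoint $z$ are
$$\theta_k^\pm(z)=z\pm\varepsilon q_k(z)/2 .$$
For a map $\theta$, define the pullbacks of a density $\rho$ and of a vector field $V$ by
$$\theta^*\rho=(\rho\circ\theta)\det\nabla\theta,\qquad \theta^*V=\operatorname{adj}(\nabla\theta)\,V\circ\theta .$$
Piola's identity gives $\operatorname{div}\theta^*V=\theta^*\operatorname{div}V$. Put
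$$B_k=\alpha(\theta_{k-1}^-)^*\nabla\Delta^{-1}\xi_k^X-\alpha'(\theta_{k-1}^+)^*\nabla\Delta^{-1}\xi_k^Y,\qquad J_k=B_k+\nabla^\perp\sum_i\chi_i\Psi[\eta_k^{q^i},H_i],$$
where the last sum runs over all $i$.

**Proposition 1.** *There are $\gamma,R$ and $\ell_0>1$, depending only on $p$, such that the following hold for every sufficiently small fixed $\delta$ and all $k\le K$.*

(a) *$\varepsilon|\nabla q_k|\le C\delta_k^{1/2}$ everywhere, with $C$ independent of $\delta$.*

(b) *For all $r<\infty$ and $1\le\ell<\ell_0$,*
$$\|q_k-q_{k-1}\|_r+\Big\|q_k-\sum_{l\le k}J_l\Big\|_r\lesssim1,$$
$$\|S_k^{p-2}\|_\ell+\Lambda_k\|f_k\|_\ell+\Lambda_k^{-1}\|\nabla\sigma_k\|_\ell\lesssim T^{p/2-1}.$$

(c) $\displaystyle \mathbb E\int_{\mathbb T}\Big(v(R,\sigma_K)+\sum_{k=1}^K\nabla f_k\cdot B_k\Big)=\kappa_pT^{p/2}+O(T^{p/2-1}).$

By (a), for small $\delta$ the maps $\theta_k^\pm$ and their convex combinations are uniformly bi-Lipschitz diffeomorphisms. Composing with them changes $\|\cdot\|_r$ by a bounded factor. Define potentials $g_k^\pm$ and a displacement field $Q$ by
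$$g_k^\pm\circ\theta_k^\pm=F_k\pm\tfrac\varepsilon2u(t_k,q_k),\qquad Q\circ\theta_K^-=q_K. \tag{5}$$
Differentiating (5) gives $(\nabla g_k^\pm)\circ\theta_k^\pm=\sigma_k$.

## 3 Asymptotics of the Matching Cost

**Theorem 1.** *For every $1<p<\infty$ there is $C_p<\infty$ such that, for all $2\le n\le m\le\infty$,*
$$\left|\Big(\frac1n+\frac1m\Big)^{-p/2}\mathbb EW_p^p(\mu_n,\nu_m)-\kappa_p\Big(\frac{\log n}{4\pi}\Big)^{p/2}\right|\le C_p(\log n)^{p/2-1}.$$

The proof is given in Appendix C. We note two special cases.

- For bipartite matching,
$$\mathbb EW_p^p(\mu_n,\nu_n)=\kappa_p\Big(\frac{\log n}{2\pi n}\Big)^{p/2}\Big(1+O\Big(\frac1{\log n}\Big)\Big).$$
In particular, the mean has no correction of relative order $\log\log n/\log n$.
- Since $\kappa_2=1$,
$$n\,\mathbb EW_2^2(\mu_n,\nu_n)=\frac{\log n}{2\pi}+O(1),\qquad n\,\mathbb EW_2^2(\mu_n,\nu_\infty)=\frac{\log n}{4\pi}+O(1).$$

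**Corollary 1.** *For large $n$, the map $x\mapsto x+\varepsilon Q(x)$ is bi-Lipschitz with constants depending only on $p$. Any measurable choice of optimal plan $\pi$ satisfies*
$$\mathbb E\int(1+|D|+|Q(x)|)^{p-2}\,|D-Q(x)|^2\,d\pi\lesssim(\log n)^{p/2-1}.$$

For $p=2$, the optimal partner of $x$ is thus within $O(n^{-1/2})$ of $x+\varepsilon Q(x)$ in root mean square.

## 4 Discussion

Theorem 1 bounds the remainder at the order predicted for $p=2$, and gives the corresponding bound for every $p>1$. We do not prove that the remainder divided by $(\log n)^{p/2-1}$ converges, nor that it stays away from zero. The case $p=1$ is not covered. There the ratio of the eigenvalues of $H$ is unbounded, and our estimates use a bound on this ratio throughout. Domains with boundary and non-uniform densities are also left open.

## Appendix A. Proofs of Lemmas 1–3

### A.1 Proof of Lemma 1

Strict convexity gives $\phi'>0$ on $(0,\infty)$, so $\phi$ is smooth there by (1). The function $w=y(p\phi-y\phi')/\phi'\ge0$ satisfies $w^2=y\phi''/\phi'$ and $w(0+)=1$. Differentiation gives
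$$w'=y(p-1-w^2)+w(1-w^2)/y .$$
The right side is positive when $w<\min(1,\sqrt{p-1})$ and negative when $w>\max(1,\sqrt{p-1})$. Hence $w$ stays between these two numbers.

Convexity and $\phi\sim y^p$ give $\phi'\sim py^{p-1}$, so $\phi'\asymp y(1+y)^{p-2}$. The eigenvalues of $H(1,q)$ are $\phi'/y$ and $w^2\phi'/y$, where $y=|q|$. By scaling, $H\asymp S^{p-2}I$.

The function $u(1,\cdot)$ is a $C^2$ solution of $\det D^2u=(pu-q\cdot\nabla u)^2$ with positive definite Hessian. It is therefore smooth at the origin too (Gilbarg and Trudinger, 2001, Lemma 17.16).

For large $y$, put $w_j=(y\partial_y)^jw$. We have
$$y^{-2}w_1=p-1-w^2+y^{-2}w(1-w^2).$$
Suppose that $w_0,\dots,w_{j-1}$ are bounded. Applying $(y\partial_y)^j$ gives
$$y\partial_yw_j=y^2\big[(-2w+O(y^{-2}))w_j+O(1)\big].$$
Since $w$ is bounded below, $w_j$ is bounded. As $y\partial_y\log\phi'=w^2$, it follows that $|\phi^{(j)}|\lesssim y^{p-j}$ for $y\ge1$.

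Scaling now gives the bounds on spatial derivatives, and (2) gives those on time derivatives. Integrating $\partial_tu\asymp S^{p-2}$ in time gives the last assertion. ∎

### A.2 Proof of Lemma 2

Let $h=\partial_tu$ if $p<2$, and $h=1$ otherwise. Then $h>0$ and $\mathcal Ah=0$. Put
$$y=|q|/\sqrt t,\qquad e(y)=\exp\big(-A/(1+y^2)\big),\qquad M_0=h\,(2-e).$$
Let $a_1,a_2\asymp1$ be the radial and tangential eigenvalues of $\frac14\sqrt{\det H}\,H^{-1}$. Then
$$\mathcal AM_0=\frac{he'}t\Big[\frac y2+\frac{a_2}y+a_1\frac{e''}{e'}+2a_1\partial_y\log h\Big],$$
where
$$\frac{e''}{e'}=\frac1y-\frac{4y}{1+y^2}+\frac{2Ay}{(1+y^2)^2}.$$
Lemma 1 shows that $\partial_y\log h$ is bounded. For large $A$ the bracket is therefore at least $c(y+1/y)$. Since $e'\asymp y(1+y^2)^{-2}$, we obtain $\mathcal AM_0\gtrsim hS^{-2}$.

For $0<\tau\le1$,
$$\mathcal A(M_0S^{-\tau})=S^{-\tau}\mathcal AM_0+O(\tau hS^{-\tau-2}).$$
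Take $M=M_0S^{-\tau}$ with $\tau$ small, and $\beta=\max(2-p,0)+\tau$. ∎

### A.3 Proof of Lemma 3

We use the dyadic scheme of Komlós, Major and Tusnády (1975). Let $\psi_P$ be the Haar function equal to $\pm|P|^{-1/2}$ on the two halves of a rectangle $P$ of the infinite bisection tree. Put $\xi^X=\sum_PG_P\psi_P$, with independent standard normal $G_P$.

Given the count $n_P$ of a rectangle that is split, generate the counts $n_P^\pm$ of its halves from $G_P$ by quantile coupling. Tusnády's inequality (Bretagnolle and Massart, 1989) states that
$$|n_P^+-n_P^--\sqrt{n_P}\,G_P|\le2+G_P^2/4 .$$
Place the points independently and uniformly in the final rectangles. Treat the second sample in the same way, independently. This proves (1).

Ordered by generation, the variables $d_P=\langle\zeta-\xi,\psi_P\rangle$ are martingale differences. Tusnády's inequality and binomial moment bounds give
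$$\|d_P\|_r\lesssim\min\big(1,(n|P|)^{-1/2}\big)\le(n|P|)^{-1/4}.$$
This also covers the rectangles that are not split, for which $d_P=-G_P$, and the second sample, since $m\ge n$. By Burkholder's inequality,
$$(\mathbb E|\langle\varphi,\zeta-\xi\rangle|^r)^{2/r}\lesssim\varepsilon\sum_P|P|^{-1/2}\langle\varphi,\psi_P\rangle^2 .$$
For the generation of rectangles of area $a$, Poincaré's inequality applied to the low frequencies of $\varphi$ gives
$$\sum_{|P|=a}\langle\varphi,\psi_P\rangle^2\lesssim\sum_\omega\min(1,a|\omega|^2)\,|\hat\varphi(\omega)|^2 .$$
Summing over generations proves (2). Burkholder's inequality also gives $\|\langle\varphi,\zeta\rangle\|_r\lesssim\|E\varphi\|_{L^2}$, where $E$ averages over the final rectangles.

For (3), take $V=\nabla\Delta^{-1}(\zeta-\Pi_\Lambda\xi)$. If $\mathcal K$ is the kernel of $\nabla\Delta^{-1}$ centered at $x$, then
$$V(x)=\langle\Pi_\Lambda\mathcal K,\zeta-\xi\rangle+\langle\mathcal K-\Pi_\Lambda\mathcal K,\zeta\rangle .$$
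By (2), the first term has $L^r(\Omega)$ norm $O((\varepsilon\Lambda)^{1/2})$. For the second, cut off the singularity at distance $\varepsilon$ to write $\mathcal K=\mathcal K'+\mathcal K''$ with
$$\|\mathcal K'\|_{L^1}\lesssim\varepsilon,\qquad\|\nabla\mathcal K''\|_{L^2}\lesssim1/\varepsilon .$$
Both $E$ and $\Pi_\Lambda$ map $L^1$ to $L^2$ with norm $O(1/\varepsilon)$, and $\|\mathcal K''-\Pi_\Lambda\mathcal K''\|_{L^2}\lesssim1/\delta$. Thus $\|E(\mathcal K-\Pi_\Lambda\mathcal K)\|_{L^2}\le C_\delta$, which proves (3).

For (4), call a split rectangle *bad* if it, or one of its ancestors, has a half on which the average of $\bar\mu$ is below $1/2$. Obtain $\mu^\circ$ from $\bar\mu$ by deleting the Haar terms of the bad rectangles. Then $\mu^\circ\ge1/2$. Each $\psi_P$ is the divergence of a uniformly bounded field supported in $P$, and $\mathbb P(P\text{ is bad})\lesssim e^{-cn|P|}$. Hölder's inequality and summation over generations give (4). ∎

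## Appendix B. Proof of Proposition 1

Until they are chosen in B.3, implied constants do not depend on $R\ge1$ or $\delta\le1$. Fix $z\in\mathbb T$ and write $\mathbb E_{k-1}=\mathbb E[\,\cdot\mid\mathcal F_{k-1}]$.

### B.1 Pathwise Bounds

Let $U_k$ be the ball of radius $C_0/\Lambda_k$ around $z$. Choose $C_0$ so that $U_k$ contains every support at step $k$ that contains $z$. Let $N_k$ be the maximum of $N_{k,i}$ over the supports meeting $U_k$.

Given $\mathcal F_{k-1}$, each $\Phi_i$ is a stationary Gaussian field with $\mathbb E_{k-1}|\nabla^j\Phi_i|^2\lesssim|H_i|^2\Lambda_k^{2j-2}$. Sobolev's inequality therefore gives $\mathbb E_{k-1}N_k^r\lesssim1$ for every $r$. Since active indices are regular,
$$\Lambda_k|f_k|+|\nabla f_k|+\Lambda_k^{-1}|\nabla^2f_k|\lesssim S_{k-1}^{p-2}N_k\quad\text{on }U_k. \tag{B.1}$$

We claim that, at each point of $U_k$,
$$q\text{ and }S\text{ move by }O(N_k^C)\text{ along the segment from }(t_{k-1},\sigma_{k-1})\text{ to }(t_k,\sigma_k). \tag{B.2}$$
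Suppose first that $N_k\le cS_{k-1}$. As long as $S$ is within a factor $2$ of its initial value, the symbol bounds show that $q$ and $S$ move at speed $O(N_k)$. For small $c$, this persists along the whole segment. If $N_k>cS_{k-1}$, then (3) and (B.1) give $S^{p-1}\lesssim N_k^C$ on the whole segment. This proves (B.2).

Since $S\ge1$, for $l<k$ we obtain
$$\frac{S_{k-1}}{S_{l-1}}+\frac{S_{l-1}}{S_{k-1}}\lesssim(N_l+\dots+N_{k-1})^C\quad\text{on }U_k. \tag{B.3}$$
Now $\nabla q_{k-1}=H^{-1}\sum_{l<k}\nabla^2f_l$. By (B.1) and (B.3), there is $\varkappa=\varkappa(p)$ such that
$$|\nabla q_{k-1}|\lesssim\Lambda_kZ_k\ \text{ on }U_k,\qquad Z_k:=1+\sum_{l<k}2^{l-k}(N_l+\dots+N_{k-1})^\varkappa . \tag{B.4}$$
This also holds for $k=K+1$. The variable $Z_k$ is $\mathcal F_{k-1}$-measurable, and its moments are bounded uniformly in $k$.

Only active indices contribute to $f_l$, so the same calculation applies with $\delta_l^{-\gamma}$ in place of $N_l$. Choose $\gamma=1/(2\varkappa)$. Then
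$$\varepsilon|\nabla q_k|\lesssim\sum_{l\le k}\delta_l^{1-\gamma\varkappa}(k-l+1)^\varkappa\lesssim\delta_k^{1/2},$$
which proves (a).

### B.2 The Effect of One Band

In this subsection $q,S,H$ are the values at $z$ after step $k-1$. Put $Z=Z_k$, $\rho=\delta_k^{1/2}$ and $\eta=\eta_k^q$. Write $|\cdot|_r$ for the conditional $L^r$ norm given $\mathcal F_{k-1}$. We compare three vectors:
$$a=\nabla f_k(z),\qquad a^1=\nabla\Big(\sum_{i\text{ regular}}\chi_i\Phi[\eta,H_i]\Big)(z),\qquad a^0=\nabla\Phi[\eta,H](z).$$
Each has conditional norm $O(S^{p-2})$. Moreover,
$$|a-a^1|_r\lesssim S^{p-2}\rho,\qquad |a^1-a^0|_r\lesssim S^{p-2}Z/S. \tag{B.5}$$

For the first bound, (a) gives $\varepsilon|q^i-q|\lesssim\rho/\Lambda_k$ whenever $z\in\operatorname{supp}\chi_i$. Replacing $q^i$ by $q$ thus multiplies the Fourier coefficients of each noise by $1+O(\rho)$. In addition, the event $N_{k,i}>\delta_k^{-\gamma}$ has conditional probability $O(\delta_k^j)$ for every $j$.

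The second bound is trivial if $Z>cS$. If $Z\le cS$, then (B.4) shows that all relevant indices are regular and that $|H_i-H|\lesssim S^{p-3}Z$. The bound follows from (4) and $\sum_i\chi_i=1$.

The multiplier of $\Psi$ is homogeneous of degree zero in $H$, and $\operatorname{adj}\nabla\theta_{k-1}^\pm=I+O(\rho)$. The same reasoning therefore gives
$$|B_k(z)-\nabla\Delta^{-1}\eta(z)|_r\lesssim\rho,\qquad |J_k(z)-H^{-1}a^0|_r\lesssim Z/S+\rho. \tag{B.6}$$

For positive definite $A$, the average of $(e\cdot Ae)^{-1}$ over unit vectors $e$ is $(\det A)^{-1/2}$. Differentiating this identity in $A$ and comparing lattice sums with integrals yields
$$\mathbb E_{k-1}[a^0\otimes a^0]=\sum_{\omega\in A_k}\frac{\omega\otimes\omega}{(\omega\cdot H^{-1}\omega)^2}=\frac{s_k}2\sqrt{\det H}\,H+O(2^{-k}S^{2p-4}). \tag{B.7}$$

Let $G$ be a symbol of order $b$, and put $G_k=G(t_k,\sigma_k(z))$. Expand $G_k$ around $(t_{k-1},\sigma_{k-1}(z))$. The terms of degree one and three in $a$, and the mixed term in $s_ka$, have conditional mean zero by symmetry. By (B.1) and (B.2), the remainder is $O(S^{b-4}N_k^C)$. Hence
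$$\mathbb E_{k-1}[G_k-G_{k-1}]=-s_k\partial_tG+\tfrac12D_\sigma^2G:\mathbb E_{k-1}[a\otimes a]+O(S^{b-4}). \tag{B.8}$$
With (B.5) and (B.7), this gives
$$\mathbb E_{k-1}[G_k-G_{k-1}]=-s_k\mathcal AG+O\big(S^{b-2}(Z/S+\rho+2^{-k})\big). \tag{B.9}$$

For the cost we need an error quadratic in $Z/S$. The relevant cancellation is
$$\mathbb E_{k-1}\big[a^1\cdot\nabla^\perp\Psi[\eta,H](z)\big]=0 .$$
The terms containing $\chi_i\nabla\Phi$ vanish because $\omega\cdot\omega^\perp=0$. Those containing $\Phi\nabla\chi_i$ vanish because both multipliers in (4) are even in $\omega$. Since $\nabla\Delta^{-1}\eta=H^{-1}a^0-\nabla^\perp\Psi$ at $z$, completing the square gives
$$\mathbb E_{k-1}\big[a^1\cdot\nabla\Delta^{-1}\eta-\tfrac12a^1\cdot H^{-1}a^1\big]=\tfrac12\mathbb E_{k-1}\big[a^0\cdot H^{-1}a^0-(a^1-a^0)\cdot H^{-1}(a^1-a^0)\big].$$
By (B.7), (B.5) and (2), the right side equals
$$s_k\partial_tu+O\big(S^{p-2}(Z^2/S^2+2^{-k})\big).$$
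Apply (B.8) to $v$, and use (B.5) and (B.6) to replace $a$ by $a^1$ and $B_k$ by $\nabla\Delta^{-1}\eta$. The terms $s_k\partial_tu$ cancel, leaving
$$\big|\mathbb E_{k-1}[v_k-v_{k-1}+a\cdot B_k(z)]\big|\lesssim S^{p-2}\big(Z^2/S^2+\rho+2^{-k}\big). \tag{B.10}$$

### B.3 Summation over the Bands

All fields below are evaluated at $z$, and all bounds are uniform in $z$.

**Negative moments.** Put $Y_l=S_{l-1}^{-\beta-2}$. Sum (B.9) with $G=M$. Since $S_0=\sqrt T$ and $S_l\ge\sqrt R$,
$$\mathbb EM_k+c\sum_{l\le k}\mathbb EY_l\le CT^{-\beta/2}+C\sum_{l\le k}\mathbb E\big[Y_l(R^{-1/2}Z_l+\delta^{1/2}+2^{-l})\big].$$
Apply (B.3) to each term of $Z_l$ and condition on the earlier bands. This gives
$$\mathbb E[Y_lZ_l]\lesssim\sum_{i\le l}2^{i-l}(l-i+1)^C\,\mathbb EY_i .$$
Hence $\sum_{l\le k}\mathbb E[Y_lZ_l]\lesssim\sum_{l\le k}\mathbb EY_l$. Also, (B.3) gives $\mathbb EY_l\lesssim l^CT^{-\beta/2-1}$, which controls the terms containing $2^{-l}$.

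Choose $R$ large and $\delta$ small, so that the remaining terms are absorbed on the left. We obtain
$$\mathbb ES_k^{-\beta}\lesssim T^{-\beta/2}\qquad(0\le k\le K). \tag{B.11}$$
Since $S_k^2\ge t_k$, for $r\ge\beta$ we have
$$(\mathbb ES_k^{-r})^{2/r}\lesssim t_k^{-1}(t_k/T)^{\beta/r}.$$
The right side has bounded sum over $k$, because $t_k\asymp1+K-k$. Hölder's inequality now yields, for every $r<\infty$,
$$\sum_{k=1}^K\big(\mathbb E(Z_k/S_{k-1})^r\big)^{2/r}\lesssim1. \tag{B.12}$$

**Proof of (b).** The bound on $q_k-q_{k-1}$ follows from (B.2). Put $e_k=q_k-q_{k-1}-J_k$. Taylor's formula gives $|q_k-q_{k-1}-H^{-1}a|_r\lesssim1/S_{k-1}$. By (B.5) and (B.6),
$$|e_k|_r\lesssim Z_k/S_{k-1}+\delta_k^{1/2}.$$
Since $\mathbb E_{k-1}J_k=0$ and $\mathcal Aq=0$, (B.9) gives
$$|\mathbb E_{k-1}e_k|\lesssim Z_k/S_{k-1}^2+\delta_k^{1/2}+2^{-k}.$$
Burkholder's inequality and (B.12) show that $q_k-\sum_{l\le k}J_l=\sum_{l\le k}e_l$ is bounded in every $L^r$.

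The $J_l$ are martingale differences with bounded moments, so $\mathbb ES_k^r\lesssim T^{r/2}$ for all $r>0$. Together with (B.11), this proves the bound on $\|S_k^{p-2}\|_\ell$. We may take $\ell_0=\beta/(2-p)$ for $p<2$, and $\ell_0=2$ otherwise. The bounds on $f_k$ and $\nabla\sigma_k$ follow from (B.1), (B.4) and Hölder's inequality.

**Proof of (c).** Sum (B.10) over $k$. By Hölder's inequality, the bound on $S_k^{p-2}$ and (B.12), the total expected error is $O(T^{p/2-1})$. The initial value is $v(T,0)=u(T,0)=\kappa_pT^{p/2}$. ∎

## Appendix C. Proofs of Theorem 1 and Corollary 1

Write $g^\pm=g_K^\pm$ and $\theta^\pm=\theta_K^\pm$. Define
$$\mathcal D=\frac1\varepsilon\Big(\int g^+d\nu_m-\int g^-d\mu_n\Big),\qquad \mathcal B_k(q,D)=\big(S(t_k,q)+|D-q|\big)^{p-2}|D-q|^2 .$$
Both results follow from three lemmas, proved in C.1–C.3.

**Lemma 4.** *If $\delta$ is small enough, then for all $k,z,D$,*
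$$\Gamma_k^\pm(z,D):=\tfrac12u(t_k,D)\mp\varepsilon^{-1}\big(g_k^\pm(z\pm\varepsilon D/2)-F_k(z)\big)\asymp\mathcal B_k(q_k(z),D).$$
*Moreover, for all $x,D$,*
$$u(R,D)-\varepsilon^{-1}\big(g^+(x+\varepsilon D)-g^-(x)\big)\asymp\mathcal B_K(Q(x),D). \tag{C.1}$$

From now on $\delta$ is fixed, depending only on $p$.

**Lemma 5.** $\mathbb E\mathcal D=\kappa_pT^{p/2}+O(T^{p/2-1})$.

**Lemma 6.** *For every $r\ge2$ there is a plan $\pi$ with $\mathbb E\int|D-Q(x)|^r\,d\pi\lesssim1$.*

**Proof of Theorem 1 and Corollary 1.** Bounded values of $n$ are covered by increasing $C_p$. The histogram $\bar\mu$ has bounded moments of every order. Lemma 3(1), Proposition 1(b) and Hölder's inequality therefore give, for $1\le\ell<\ell_0$,
$$\Big(\mathbb E\int S(R,Q)^{\ell(p-2)}\,d\mu_n\Big)^{1/\ell}\lesssim T^{p/2-1}. \tag{C.2}$$

For the upper bound, use the plan of Lemma 6 with $r$ large. We have $|D|^p\le u(R,D)$ and
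$$\mathcal B_K(Q,D)\le S(R,Q)^{p-2}(1+|D-Q|)^{\max(p,2)}.$$
Integrating (C.1) and using (C.2) with Hölder's inequality gives
$$\varepsilon^{-p}\,\mathbb EW_p^p\le\mathbb E\mathcal D+CT^{p/2-1}.$$

For the lower bound, Lemma 1 gives $|D|^p\ge u(R,D)-CS(R,D)^{p-2}$. For every $\tau>0$,
$$S(R,D)^{p-2}\le\tau\,\mathcal B_K(Q,D)+C_\tau S(R,Q)^{p-2}.$$
To see this, put $d=|D-Q|$ and take $A$ large. If $d\le\max(A,S(R,Q)/2)$, the two values of $S$ are comparable, with a constant depending on $A$. Otherwise $\mathcal B_K\gtrsim d^p$, while the left side is $O(\max(1,d^{p-2}))$.

Taking $\tau$ small in this inequality and using (C.1), we find that every plan satisfies
$$\int|D|^p\,d\pi\ge\mathcal D+c\int\mathcal B_K(Q(x),D)\,d\pi-C\int S(R,Q)^{p-2}\,d\mu_n. \tag{C.3}$$
The theorem follows from (C.2), Lemma 5 and $T=\log n/(4\pi)+O(1)$.

Applying (C.3) to an optimal plan and using the upper bound gives the estimate in the corollary. The map in the corollary is $\theta^+\circ(\theta^-)^{-1}$, which is uniformly bi-Lipschitz. ∎

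### C.1 Proof of Lemma 4

Lift all maps to $\mathbb R^2$, and omit the time $t_k$. Put $q=q_k(z)$ and $d=|D-q|$. Let $z'$ solve $\theta_k^\pm(z')=z\pm\varepsilon D/2$, and put $q'=q_k(z')$. Then $|z'-z|=\varepsilon|D-q'|/2$, so Proposition 1(a) gives
$$|q'-q|\le C\delta^{1/2}d. \tag{C.4}$$
By (5),
$$\Gamma_k^\pm(z,q)=0,\qquad \nabla_D\Gamma_k^\pm(z,D)=\tfrac12\big(\nabla u(D)-\nabla u(q')\big).$$
Since $p>1$, integrating $H\asymp S^{p-2}I$ along segments gives
$$\big(\nabla u(D)-\nabla u(q)\big)\cdot(D-q)\asymp\mathcal B_k(q,D),$$
$$|\nabla u(q')-\nabla u(q)|\lesssim(S(q)+|q'-q|)^{p-2}|q'-q|\lesssim\delta^{\min(1,p-1)/2}(S(q)+d)^{p-2}d .$$
For small $\delta$, therefore, $\nabla_D\Gamma_k^\pm\cdot(D-q)\asymp\mathcal B_k(q,D)$. Integration along the segment from $q$ to $D$ proves the first assertion.

Now take $k=K$ and $z=x+\varepsilon D/2$. The left side of (C.1) is $\Gamma_K^+(z,D)+\Gamma_K^-(z,D)$. For the minus sign, $q'=Q(x)$. Thus (C.4) gives $\mathcal B_K(q,D)\asymp\mathcal B_K(Q(x),D)$. ∎

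### C.2 Proof of Lemma 5

By Lemma 3(1),
$$\mathbb E\mathcal D=\mathbb E\Big[\frac1\varepsilon\int_{\mathbb T}(g^+-g^-)+\alpha'\langle g^+,\zeta^Y\rangle-\alpha\langle g^-,\zeta^X\rangle\Big]. \tag{C.5}$$

**The Lebesgue term.** The Jacobians of the endpoint maps are
$$\det\nabla\theta^\pm=1\pm\frac\varepsilon2\operatorname{div}q_K+\frac{\varepsilon^2}4\det\nabla q_K. \tag{C.6}$$
Changing variables in (5) gives
$$\frac1\varepsilon\int(g^+-g^-)=\int F_K\operatorname{div}q_K+\int u(R,q_K)\Big(1+\frac{\varepsilon^2}4\det\nabla q_K\Big).$$
The integral of $u(R,q_K)\det\nabla q_K$ vanishes, because it is the integral over the torus of the pullback of an exact two-form on $\mathbb R^2$. After integration by parts,
$$\frac1\varepsilon\int(g^+-g^-)=\int v(R,\sigma_K). \tag{C.7}$$

**The noise terms.** The functions $g_0^\pm$ are constant and do not contribute. Put $d_k=g_k^\pm-g_{k-1}^\pm$. Taking $D=q_{k-1}(z)$ in the definition of $\Gamma_k^\pm$ gives
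$$d_k\circ\theta_{k-1}^\pm-f_k=\pm\varepsilon\Big[\tfrac12\big(u(t_k,q_{k-1})-u(t_{k-1},q_{k-1})\big)-\Gamma_k^\pm(\cdot,q_{k-1})\Big].$$
Fix $1<\ell<\min(\ell_0,2)$, with conjugate exponent $r$. Lemma 4 and Proposition 1(b) give
$$\|d_k\circ\theta_{k-1}^\pm-f_k\|_\ell\lesssim\varepsilon T^{p/2-1}. \tag{C.8}$$
Since $(\nabla g_k^\pm)\circ\theta_k^\pm=\sigma_k$, they also give
$$\|(\Lambda_k^2-\Delta)d_k\|_\ell\lesssim\Lambda_kT^{p/2-1}.$$
Lemma 3(2), applied to the kernel of $(\Lambda_k^2-\Delta)^{-1}$, yields
$$\|(\Lambda_k^2-\Delta)^{-1}(\zeta-\xi)\|_r\lesssim(\varepsilon/\Lambda_k)^{1/2}.$$
By Hölder's inequality,
$$\mathbb E|\langle d_k,\zeta-\xi\rangle|\lesssim\delta_k^{1/2}T^{p/2-1}.$$

The function $d_k$ is $\mathcal F_k$-measurable, so $\mathbb E\langle d_k,\xi\rangle=\mathbb E\langle d_k,\Pi_{\Lambda_k}\xi\rangle$. As $\|\Pi_{\Lambda_k}\xi\|_r\lesssim\Lambda_k$, (C.8) lets us replace $d_k$ by $f_k\circ(\theta_{k-1}^\pm)^{-1}$ with error $O(\delta_kT^{p/2-1})$. The latter function has conditional mean zero given $\mathcal F_{k-1}$, so only the $k$-th band contributes. Hence
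$$\mathbb E\langle d_k,\zeta\rangle=-\mathbb E\int\nabla f_k\cdot(\theta_{k-1}^\pm)^*\nabla\Delta^{-1}\xi_k+O(\delta_k^{1/2}T^{p/2-1}).$$
Sum over $k$. The last two terms of (C.5) have total mean
$$\sum_k\mathbb E\int\nabla f_k\cdot B_k+O(T^{p/2-1}).$$
Together with (C.7) and Proposition 1(c), this proves the lemma. ∎

### C.3 Proof of Lemma 6

We use the following transport inequality (see Peyre, 2018, and Ledoux, 2017). If $\rho_0\ge0$ and $\rho_1\ge c$ are probability densities and $\rho_0-\rho_1=\operatorname{div}V$, then
$$W_r(\rho_0,\rho_1)\le r\,c^{1/r-1}\|V\|_{L^r}. \tag{C.9}$$
Indeed, the curve $\rho_\lambda=(1-\lambda)\rho_0+\lambda\rho_1$ solves the continuity equation with velocity $V/\rho_\lambda$. Its $W_r$-speed is thus at most $(\lambda c)^{1/r-1}\|V\|_{L^r}$, and integration in $\lambda$ gives (C.9).

We claim that
$$(\theta^-)^*\bar\mu-(\theta^+)^*\bar\nu=\varepsilon\operatorname{div}V\qquad\text{with }\|V\|_r\lesssim1. \tag{C.10}$$
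The quadratic terms in (C.6) cancel, so the left side divided by $\varepsilon$ equals
$$-\operatorname{div}q_K+\alpha(\theta^-)^*\zeta^X-\alpha'(\theta^+)^*\zeta^Y .$$
By Lemma 3(3), we may replace each $\zeta$ by $\sum_k\xi_k$, at the cost of the divergence of a field bounded in $\|\cdot\|_r$.

Next put $\vartheta_\lambda=(1-\lambda)\theta_{k-1}^\pm+\lambda\theta^\pm$. Differentiating the pullback in $\lambda$ gives
$$(\theta^\pm)^*\xi_k-(\theta_{k-1}^\pm)^*\xi_k=\operatorname{div}\int_0^1(\xi_k\circ\vartheta_\lambda)\operatorname{adj}(\nabla\vartheta_\lambda)\,(\theta^\pm-\theta_{k-1}^\pm)\,d\lambda .$$
The field on the right has $\|\cdot\|_r$ norm at most
$$C\varepsilon\,\|\xi_k\|_{2r}\,\|q_K-q_{k-1}\|_{2r}\lesssim\delta_k(K-k+1),$$
which has bounded sum over $k$. After these replacements, what remains is
$$\operatorname{div}\Big(\sum_kB_k-q_K\Big)=\operatorname{div}\Big(\sum_kJ_k-q_K\Big).$$
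Proposition 1(b) now proves (C.10).

The density $(\theta^-)^*\mu^\circ$ is bounded below. Compare both densities in (C.10) with it, using (C.9) and Lemma 3(4). This gives
$$\mathbb EW_r^r\big((\theta^-)^*\bar\mu,(\theta^+)^*\bar\nu\big)\lesssim\varepsilon^r .$$
Passing from a sample to its histogram moves mass by $O(\varepsilon)$. The same bound therefore holds for the images of $\mu_n$ and $\nu_m$ under $(\theta^-)^{-1}$ and $(\theta^+)^{-1}$.

Take an optimal coupling $(z,z')$ of these two images, lifted so that $z'-z$ is a shortest vector. Put
$$x=\theta^-(z),\qquad D=\frac{z'-z}\varepsilon+\frac{q_K(z)+q_K(z')}2 .$$
Then $x+\varepsilon D=\theta^+(z')$, so this defines a plan. Since $Q(x)=q_K(z)$, Proposition 1(a) gives $|D-Q(x)|\lesssim|z'-z|/\varepsilon$. The lemma follows. ∎
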